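\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\cC}{\mathcal C}
\newcommand{\Dloc}{\mathcal D_{\mathrm{loc}}}
\newcommand{\Dmf}{\mathcal D_{\mathrm{mf}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\hd}{\mathsf d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Av}{Av}
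\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\title[Cutoff for three classical shuffles]{Cutoff for the fifteen puzzle, the overhand shuffle and the Rudvalis shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Markov chains, card shuffling, fifteen puzzle, mixing time, cutoff}

\begin{document}

\begin{abstract}
We prove total variation cutoff for three classical random walks on permutations. The fifteen puzzle on the $n\times n$ torus, with a move attempted at each step with probability $p$, mixes at time $\frac{\pi-1}{p\pi^2}n^4\log n$. The overhand shuffle of $n$ cards with cut probability $p$ mixes at time $\frac{p^2}{2\pi^2(1-p)}n^2\log n$. The Rudvalis shuffle mixes at time $\frac{1-p}{8\pi^2p}n^3\log n$. The three results follow from one criterion, which requires neither monotonicity nor reversibility.
\end{abstract}

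\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Consider a shuffle of $N$ cards in which each card moves diffusively and forgets its position at rate $\lambda$. Wilson's method \cite{Wil04} sums a one-card eigenfunction over many cards, and typically shows that the deck is not mixed before time $(2\lambda)^{-1}\log N$. One expects this bound to be sharp, so that the distance to equilibrium falls from $1$ to $0$ in a much shorter time. This is the cutoff phenomenon; see \cite{LP17} for background.

The matching upper bound is the difficult half. The known proofs concern dynamics made of adjacent transpositions, and rely on their monotonicity or on other special features. We give a criterion for the upper bound which needs little more than Wilson's second moment estimate, and apply it to three of the oldest examples.

\subsection{Three classical shuffles}
In the \emph{fifteen puzzle}, numbered tiles and one hole fill an $n\times n$ board with periodic boundary, and the hole performs a random walk. Diaconis \cite{Dia88} asked for the mixing time. Morris and Raymer \cite{MR17} placed it between constant multiples of $n^4\log n$ and $n^4\log^2n$. Chu and Hough \cite{CH19} improved the upper bound to $O(n^4\log n)$ and found the Brownian limit of a single tile. The factor $\pi-1$ in the diffusion constant of a tile goes back to Brummelhuis and Hilhorst \cite{BH88}.

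In the \emph{overhand shuffle}, the deck is cut into small packets whose order is reversed. Pemantle \cite{Pem89} proved that $O(n^2\log n)$ shuffles suffice, and Jonasson \cite{Jon06} proved a lower bound of the same order.

In the \emph{Rudvalis shuffle}, the top card is moved to one of the two bottom positions. Hildebrand \cite{Hil90} proved the upper bound $O(n^3\log n)$, and Wilson \cite{Wil03} proved a lower bound of the same order.

To our knowledge, in all three cases the mixing time was known only up to a constant factor, and cutoff was open. We prove cutoff and identify the constants.

\subsection{A short review of related models and results}
\subsubsection{Adjacent transpositions and exclusion}
Lacoin \cite{Lac16} proved cutoff for the adjacent transposition shuffle and the exclusion process on a segment. Nam and Nestoridi \cite{NN19} treated a systematic scan of the segment. Yang \cite{Yan24} extended the result for exclusion to inhomogeneous conductances, and Tang and Yang \cite{TY26} did so for the shuffle. Defant \cite{Def26} proved cutoff for adjacent transpositions on a cycle. Chen \cite{Che26} and Hermon, Kozma and Salez \cite{HKS26} proved it for exclusion on tori of any dimension. None of these results covers the chains considered here.

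\subsubsection{The method and its sources}
We follow the plan of \cite{Yan24}, which builds on \cite{Wil04,Lac16}. There, the one-particle eigenfunctions in an inhomogeneous medium are shown to be close to Fourier modes. Their sums over all particles control a coarse \emph{skeleton} of the configuration. The censoring inequality of Peres and Winkler \cite{PW13} then brings the blocks of the skeleton to equilibrium.

For a tile of the fifteen puzzle the inhomogeneity is the hole, and we homogenize the eigenfunction around it. Our skeleton records how many cards from each block lie in each block. In the absence of a monotone coupling we replace censoring by an entropy estimate, based on the following observation. A random walk on a group can be prolonged on the left or on the right, with the same loss of entropy. This single loss therefore controls local equilibrium both among the positions and among the labels, and a permutation in local equilibrium on both sides is described by its skeleton.

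Splitting entropy into a local and a coarse part is the two-scale method; see for example \cite{GOVW09}. Morris \cite{Mor09} used entropy to analyse shuffles that contain independent random transpositions. Lemma~\ref{lem:info} combines two known ideas: entropy increments control distances between laws \cite{BDKY15}, and mutual information is superadditive over independent inputs \cite{BJKS04}. Our path arguments are those of \cite{DSC93}.

\section{Models and results}

\subsection{Models}
Fix $p\in(0,1)$. We write $\Sym(V)$ and $\Alt(V)$ for the symmetric and alternating groups of a set $V$. The permutation $\sigma_t$ sends each card, labelled by its initial position, to its position at time $t$.

\smallskip
\emph{The fifteen puzzle.} The hole starts at $0\in\Z_n^2$. At each step it stays put with probability $1-p$, and otherwise it is exchanged with a uniformly chosen neighbouring tile. Let $h_t$ be its position, and measure the positions of the tiles relative to $h_t$, so that $V=\Z_n^2\setminus\{0\}$. Let $U=\{\pm\mathbf e_1,\pm\mathbf e_2\}$. A move in direction $e\in U$ acts on $V$ by
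\[
s_e(y)=y-e\quad(y\ne e),\qquad s_e(e)=-e .
\]
Thus $(\sigma_t,h_t)$ is a symmetric random walk on the subgroup $\G$ of $\Sym(V)\times\Z_n^2$ generated by the four elements $(s_e,e)$. This group is the set of reachable boards.

\smallskip
\emph{The overhand shuffle.} Here $V=\{1,\dots,n\}$. Each of the $n-1$ gaps is cut independently with probability $p$, and the order of the cards inside each packet is reversed. The physical shuffle differs from this one by a reversal of the whole deck. That reversal commutes with the step in law, so it does not affect the distance to equilibrium.

\smallskip
\emph{The Rudvalis shuffle.} Again $V=\{1,\dots,n\}$. The top card, at position $1$, is moved to position $n-1$ with probability $p$, and to position $n$ otherwise.

\smallskip
For the two card shuffles, $\G=\Sym(V)$. In each model let $\tmix(\eps)$ be the first time at which the total variation distance to the uniform law on $\G$ is at most $\eps$. It does not depend on the initial state.

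\begin{theorem}\label{th:main}
For all $p,\eps\in(0,1)$, as $n\to\infty$,
\begin{align*}
\text{fifteen puzzle:}&& \tmix(\eps)&=\frac{\pi-1}{p\,\pi^2}\,n^4\log n+O\big(n^4(\log\log n)^2\big),\\
\text{overhand shuffle:}&& \tmix(\eps)&=\frac{p^2}{2\pi^2(1-p)}\,n^2\log n+O\big(n^2(\log\log n)^2\big),\\
\text{Rudvalis shuffle:}&& \tmix(\eps)&=\frac{1-p}{8\pi^2p}\,n^3\log n+O\big(n^3(\log\log n)^2\big).
\end{align*}
In particular, all three chains exhibit cutoff.
\end{theorem}

\begin{rem}
The choices $p=1/2$ and $p=4/5$ give the versions of the puzzle in \cite{MR17} and \cite{CH19}. For the Rudvalis shuffle, the first-order lower bound is Wilson's \cite{Wil03}. We do not claim that the error terms are optimal.
\end{rem}

\subsection{A general criterion}
Let $V$ be $\{1,\dots,n\}$ (dimension $d=1$) or $\{0,\dots,n-1\}^2\setminus\{0\}$ (dimension $d=2$), and put $N=|V|$. Let $\G$ be a subgroup of $\Sym(V)$, or of $\Sym(V)\times\Z_n^2$, which contains $\Alt(V)$. Consider a random walk $Y_t=g_t\cdots g_1$ on $\G$ with i.i.d.\ steps. Let $\sigma_t\in\Sym(V)$ be its first component, and $Z_t$ its class in $\G/\Alt(V)$.

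For a random element $Y$ of a finite set, $H(Y)$ denotes its relative entropy with respect to the uniform law. We abbreviate $H(t)=H(Y_t)$. The Hellinger distance between the laws of $Y$ and $Y'$ is given by
\[
\hd(Y,Y')^2=\sum_y\Big(\sqrt{\Pb[Y=y]}-\sqrt{\Pb[Y'=y]}\Big)^2 .
\]
For a random element $Y$ of $\G$ and $\gamma\in\G$, set
\[
\delta^L_Y(\gamma)=\hd(Y,\gamma Y)^2,\qquad \delta^R_Y(\gamma)=\hd(Y,Y\gamma)^2 .
\]
Let $\cC$ be the set of \emph{local} $3$-cycles, those supported on a path $x\sim y\sim z$ of nearest neighbours in $V$. Writing $\Av$ for a uniform average, define
\[
\Dloc(Y)=\sum_{\gamma\in\cC}\big(\delta_Y^L(\gamma)+\delta_Y^R(\gamma)\big),
\qquad
\Dmf(Y)=N\Av_{\gamma\ \text{3-cycle}}\delta_Y^L(\gamma).
\]
Since the $3$-cycles form a conjugacy class, $\Dmf$ is unchanged if $\delta^L$ is replaced by $\delta^R$.

Finally, fix one of two families of modes. The first is $\varphi_k(x)=e^{2\pi\ii k\cdot x/n}$ with $k\in\Z^d$. The second, for $d=1$, is $\varphi_k(x)=\cos(\pi k(x-\frac12)/n)$ with $k\ge0$. For $A\subset V$, put
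\[
X_{k,A}(\sigma)=\sum_{x\in A}\varphi_k(\sigma(x)).
\]
The following assumptions involve a constant $C_0\geq1$, a number $\lambda=\lambda_n>0$ and an integer $T=T_n\geq1$ with $\lambda T\le1/4$. They are required for all large $n$.

\begin{assumption}\label{as:modes}
For $0<|k|\le n^{1/4}$ there are numbers $\lambda_k\ge\lambda$, with equality for some $k$ with $|k|=1$, such that for all $A\subset V$ and $t\ge0$,
\[
\E\Big[\big(|X_{k,A}(\sigma_t)|-e^{-\lambda_kt}|X_{k,A}(\mathrm{id})|\big)^2\Big]\le N(|k|\log n)^{C_0}.
\]
\end{assumption}

\begin{assumption}\label{as:local}
For all $t\ge0$,
\[
\Dloc(Y_{t+T})\le\frac{(\log n)^{C_0}}{\lambda Tn^2}\big(H(t)-H(t+T)\big)+n^{-4}.
\]
\end{assumption}

\begin{assumption}\label{as:global}
We have $H(Z_t)\le1/n$ for $t\ge1/\lambda$, and for all $t\ge0$,
\[
\Dmf(Y_{t+T})\le\frac{C_0}{\lambda T}\big(H(t)-H(t+T)\big).
\]
\end{assumption}

\begin{theorem}\label{th:criterion}
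Under Assumptions \ref{as:modes}, \ref{as:local} and \ref{as:global}, for every $\eps\in(0,1)$,
\[
\tmix(\eps)=\frac{\log N}{2\lambda}+O\Big(\frac{(\log\log n)^2}{\lambda}\Big).
\]
\end{theorem}

\subsection*{Organization}
Section~\ref{sec:prelim} collects tools. Sections~\ref{sec:lower} and~\ref{sec:upper} prove the lower and upper bounds of Theorem~\ref{th:criterion}. Appendices~\ref{app:over}, \ref{app:rud} and~\ref{app:puzzle} verify the assumptions and compute $\lambda$ for the three models, which proves Theorem~\ref{th:main}. The letters $c,C$ denote positive constants that may change from line to line and depend at most on $p$ and $C_0$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropy and Hellinger distance}
The function $\hd$ is a metric on laws, and it does not increase when the same Markov kernel is applied to both laws. Its square is at most the relative entropy, and at most twice the total variation distance. Let $\delta$ stand for $\delta_Y^L$ or $\delta_Y^R$. The triangle inequality gives
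\begin{equation}\label{eq:word}
\delta(\gamma_1\cdots\gamma_r)\le r\sum_{j=1}^r\delta(\gamma_j).
\end{equation}
If $g$ is an independent copy of $Y_s$, then $Y_{t+s}$ has the law of $gY_t$ and also that of $Y_tg$. Hence $\delta^L_{Y_t}(\gamma)$ and $\delta^R_{Y_t}(\gamma)$ are both non-increasing in $t$.

\begin{lemma}\label{lem:info}
Let $g$ be a copy of $Y_s$. Let $\xi_1,\dots,\xi_r$ be mutually independent, finitely valued random variables defined on the same space as $g$. Suppose that for each $j$ there are $\gamma_j\in\G$ and two distinct values $a_j,b_j$, each taken by $\xi_j$ with probability at least $\rho$, with the following property: the law of $g$ given $\xi_j=b_j$ is within total variation distance $\eta$ of the law of $\gamma_jg$ given $\xi_j=a_j$. Then, for all $t\geq0$,
\[
\sum_{j=1}^r\delta^L_{Y_{t+s}}(\gamma_j)\le\frac3\rho\big(H(t)-H(t+s)\big)+6r\eta .
\]
The same holds with $g\gamma_j$ in place of $\gamma_jg$ and $\delta^R$ in place of $\delta^L$.
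\end{lemma}

\begin{proof}
Take $Y_t$ independent of $(g,\xi)$, and put $W=gY_t$. Write $I$ for mutual information. Given $g$, the Shannon entropy of $W$ is that of $Y_t$, so $I(g;W)=H(t)-H(t+s)$. By the independence of the $\xi_j$ and the data processing inequality,
\[
\sum_jI(\xi_j;W)\le I(\xi;W)\le I(g;W).
\]
Fix $j$, and let $W^a,W^b$ have the laws of $W$ given $\xi_j=a_j$ and $\xi_j=b_j$. Then
\[
I(\xi_j;W)\ge\rho\big(\hd(W^a,W)^2+\hd(W^b,W)^2\big),\qquad \hd(W^b,\gamma_jW^a)^2\le2\eta .
\]
Now use $\hd(W,\gamma_jW)\le\hd(W,W^b)+\hd(W^b,\gamma_jW^a)+\hd(W^a,W)$, take squares and sum over $j$. For the second statement take $W=Y_tg$.
\end{proof}

\subsection{Lifted eigenfunctions}
The next lemma is Wilson's second moment estimate, in the form needed for approximate eigenfunctions (compare \cite{Wil03,Jon06}).

\begin{lemma}\label{lem:wilson}
Let $\Phi_t$ be a complex function of $Y_t$, let $(\mathcal F_t)$ be the natural filtration, and let $\Lambda\in\mathbb C$ satisfy $0<|\Lambda|<1$. Suppose that, for all $t$,
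\begin{gather*}
\big|\E[\Phi_{t+1}\mid\mathcal F_t]-\Lambda\Phi_t\big|\le(1-|\Lambda|)R,\qquad
\Var(\Phi_{t+1}\mid\mathcal F_t)\le(1-|\Lambda|)R^2,\\
\big||\Phi_t|-|X_{k,A}(\sigma_t)|\big|\le R .
\end{gather*}
Then $\E\big[(|X_{k,A}(\sigma_t)|-|\Lambda|^t|X_{k,A}(\mathrm{id})|)^2\big]\le16R^2$ for all $t$.
\end{lemma}

\begin{proof}
Write $\Phi_{s+1}=\Lambda\Phi_s+r_s+m_s$, where $|r_s|\le(1-|\Lambda|)R$ and the $m_s$ are martingale differences. Then
\[
\Phi_t-\Lambda^t\Phi_0=\sum_{s<t}\Lambda^{t-1-s}r_s+\sum_{s<t}\Lambda^{t-1-s}m_s .
\]
Each sum has $L^2$ norm at most $R$. Replacing $|\Phi|$ by $|X_{k,A}|$ at times $0$ and $t$ adds at most $2R$.
\end{proof}

\subsection{Comparison with random transpositions}
We write $\Ent(f)=\E[f\log f]-\E f\log\E f$. Here and in Section~\ref{sec:upper}, $\Ent$ and $\|\cdot\|$ refer to the uniform probability measure on the domain, and $\|\cdot\|$ is the $L^2$ norm. The following result is due to Salez \cite{Sal21}, and to Lee and Yau \cite{LY98} when all colours are distinct.

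\begin{theorema}\label{th:lsi}
Consider the colourings of $m$ sites with a prescribed number of sites of each colour. Suppose there are at least two colours, each used at least $m_*$ times. There is a universal $C$ such that every real function $u$ on this set satisfies
\[
\Ent(u^2)\le Cm\log(m/m_*)\Av_\tau\|u-u(\tau\,\cdot)\|^2,
\]
where $\tau$ runs over the transpositions of sites.
\end{theorema}

Let $B\subset V$ with $|B|\geq4$. The product of two independent uniform transpositions of $B$ is a mixture of the identity, a uniform $3$-cycle and a uniform double transposition. The last is a product of two $3$-cycles, each of them uniform. So \eqref{eq:word} gives
\begin{equation}\label{eq:double}
\Av_{\tau,\tau'\subset B}\delta(\tau\tau')\le4\Av_{\gamma\subset B}\delta(\gamma),
\end{equation}
where $\gamma$ runs over the $3$-cycles of $B$.

\begin{lemma}\label{lem:paths}
Let $B\subset V$ be an interval or a rectangle, possibly with one corner removed, whose sides lie between $\ell/2$ and $2\ell$, where $\ell\geq 6$. Then
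\[
|B|\Av_{\gamma\subset B}\delta(\gamma)\le C\ell^2\sum_{\gamma\in\cC,\ \gamma\subset B}\delta(\gamma).
\]
In particular, $\Dmf\le Cn^2\Dloc$.
\end{lemma}

\begin{proof}
Join each ordered pair of sites by a path in $B$ consisting of at most one horizontal and one vertical segment. One of the two such paths avoids the missing corner. If $t_1,\dots,t_r$ are the transpositions along the path from $y$ to $x$, then $(y\,x)=t_1\cdots t_r\cdots t_1$.

A $3$-cycle $(y\,x)(y\,z)$ is thus a word of even length $O(\ell)$ in which consecutive letters share a site. Grouping the letters in pairs and dropping the trivial pairs, we obtain a product of $O(\ell)$ local $3$-cycles. A given local $3$-cycle appears a bounded number of times in each word, and it appears in a proportion $O(\ell^{1-d})$ of the words. We conclude by \eqref{eq:word}.
\end{proof}

\section{The lower bound on the mixing time}\label{sec:lower}

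\begin{proposition}\label{prop:lower}
Under Assumption \ref{as:modes}, for every $\eps\in(0,1)$ and all large $n$,
\[
\tmix(\eps)\ge\frac{\log N}{2\lambda}-\frac{(C_0+2)\log\log n}{\lambda}.
\]
\end{proposition}

\begin{proof}
Take $k$ with $|k|=1$ and $\lambda_k=\lambda$, and let $A=\{x:\operatorname{Re}\varphi_k(x)\ge1/2\}$. Then $|X_{k,A}(\mathrm{id})|\ge cN$. If $t$ is at most the stated bound, we have
\[
e^{-\lambda t}|X_{k,A}(\mathrm{id})|\ge c\sqrt N(\log n)^{C_0+2}.
\]
By Assumption \ref{as:modes} and Chebyshev's inequality, $|X_{k,A}(\sigma_t)|\ge\sqrt N\log n$ with probability $1-o(1)$.

At equilibrium, $\sigma(A)$ is a uniform subset of size $|A|$. Since $|\sum_{x\in V}\varphi_k(x)|\le1$, we have $\E|X_{k,A}|^2\le CN$. The same event therefore has probability $o(1)$ at equilibrium.
\end{proof}

\section{The upper bound on the mixing time}\label{sec:upper}

\begin{proposition}\label{prop:upper}
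Under Assumptions \ref{as:modes}, \ref{as:local} and \ref{as:global}, for all large $n$ we have $H(t)\le1/\log n$ whenever
\[
t\ge\frac{\log N}{2\lambda}+\frac{C(\log\log n)^2}{\lambda}.
\]
\end{proposition}

Together with Pinsker's inequality and Proposition~\ref{prop:lower}, this proves Theorem~\ref{th:criterion}.

\subsection{Two static inequalities}
Set
\[
J=\big\lceil(\log n)^{1+C_0/2}\big\rceil,\qquad K=J^d,\qquad Q=K^5 .
\]
Divide each coordinate range into $J$ intervals whose lengths differ by at most one. This partitions $V$ into blocks $B_1,\dots,B_K$, to which Lemma~\ref{lem:paths} applies with $\ell=n/J$.

\begin{proposition}\label{prop:static}
Let $\sigma$ be a random permutation of $V$ with deterministic sign. Let $H(\sigma)$ be its relative entropy with respect to the uniform law on the permutations of that sign. For all large $n$,
\begin{align}
H(\sigma)&\le\frac{Cn^2\log n}{J^2}\Dloc(\sigma)+K^C\log n+\frac{K^C}{N}\sum_{a=1}^K\sum_{0<|k|\le Q}\E|X_{k,B_a}(\sigma)|^2,\label{eq:S1}\\
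H(\sigma)&\le\frac{Cn^2\log n}{J^2}\Dloc(\sigma)+C(\log K)\,\Dmf(\sigma).\label{eq:S2}
\end{align}
\end{proposition}

The first inequality will bring the entropy down to a power of $\log n$. The second has no additive error and will remove the rest.

In the next three subsections, $f$ is the density of $\sigma$ on its parity class and $u=\sqrt f$. Thus $H(\sigma)=\Ent(f)$, $\delta^L(\gamma)=\|u-u(\gamma\,\cdot)\|^2$ and $\delta^R(\gamma)=\|u-u(\cdot\,\gamma)\|^2$.

\subsection{Equilibrium inside the blocks}
Let $\Pi$ be the operator that averages over a subgroup of $\Alt(V)$, acting on the left or on the right. The difference $\Ent(f)-\Ent(\Pi f)$ is the relative entropy of $f$ with respect to $\Pi f$. It is also the mean, over the orbits, of the entropy of $f$ on an orbit. If two such operators $\Pi,\Pi'$ commute, the data processing inequality gives $\Ent(\Pi f)-\Ent(\Pi\Pi'f)\le\Ent(f)-\Ent(\Pi'f)$. Therefore
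\begin{equation}\label{eq:commute}
\Ent(f)-\Ent(\Pi\Pi'f)\le\big[\Ent(f)-\Ent(\Pi f)\big]+\big[\Ent(f)-\Ent(\Pi'f)\big].
\end{equation}
Let $\Gamma_0=\prod_a\Alt(B_a)$, and let $\Pi^L$ and $\Pi^R$ average over $\Gamma_0$ on the left and on the right.

\begin{lemma}\label{lem:blocks}
We have
\[
\Ent(f)-\Ent(\Pi^Rf)\le\Ent(f)-\Ent(\Pi^L\Pi^Rf)\le\frac{Cn^2\log n}{J^2}\Dloc(\sigma).
\]
\end{lemma}

\begin{proof}
The first inequality is convexity. For the second, let $B$ be a block, $w$ a function on $\Alt(B)$, and $\tau'$ a transposition of $B$. Extend $w$ to $\Sym(B)$ by setting $\tilde w(\omega)=w(\tau'\omega)$ for odd $\omega$. Then $\Ent(\tilde w^2)=\Ent(w^2)$, and $\|\tilde w-\tilde w(\tau\,\cdot)\|=\|w-w(\tau'\tau\,\cdot)\|$ for every transposition $\tau$. Theorem~\ref{th:lsi}, averaged over $\tau'$, gives
\[
\Ent(w^2)\le C|B|\log n\Av_{\tau,\tau'\subset B}\|w-w(\tau'\tau\,\cdot)\|^2 .
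\]
By inversion, the same holds for right multiplication.

Apply this to $u$ on each orbit of $\Alt(B)$, and use \eqref{eq:double} and Lemma~\ref{lem:paths}. Averaging over $\Alt(B)$, on either side, lowers $\Ent(f)$ by at most
\[
\frac{Cn^2\log n}{J^2}\sum_{\gamma\in\cC,\ \gamma\subset B}\delta(\gamma),
\]
where $\delta$ refers to the same side. The $2K$ averaging operators, one for each block and each side, commute. The lemma follows by iterating \eqref{eq:commute}.
\end{proof}

\subsection{The skeleton: proof of \eqref{eq:S1}}
The skeleton of $\sigma$ is the matrix $M_{ab}=|\sigma(B_a)\cap B_b|$. Its equilibrium mean is $\bar M_{ab}=|B_a||B_b|/N\ge cN/K^2$. The proportion of permutations in $\Sym(V)$ with skeleton $m$ is
\[
\frac{\prod_a(|B_a|!)^2}{N!\prod_{a,b}m_{ab}!}
\ge N^{-CK^2}\exp\Big(-\sum_{a,b}m_{ab}\log\frac{m_{ab}}{\bar M_{ab}}\Big)
\ge N^{-CK^2}\exp\Big(-\sum_{a,b}\frac{(m_{ab}-\bar M_{ab})^2}{\bar M_{ab}}\Big),
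\]
by Stirling's formula and $\log x\le x-1$.

These permutations form one double coset of $\prod_a\Sym(B_a)$. Since $\Gamma_0$ is a normal subgroup of index $2^K$ in that group, they split into at most $4^K$ double cosets of $\Gamma_0$, all of the same size. The density $\Pi^L\Pi^Rf$ is constant on each double coset of $\Gamma_0$, and gives it the same mass as $f$ does. Its entropy is therefore at most the expectation of minus the logarithm of the uniform measure of $\Gamma_0\sigma\Gamma_0$. Hence
\begin{equation}\label{eq:skeleton}
\Ent(\Pi^L\Pi^Rf)\le CK^2\log n+\frac{CK^2}{N}\sum_{a,b}\E\big[(M_{ab}-\bar M_{ab})^2\big].
\end{equation}

We now pass to the modes. The Fourier coefficients of the indicator of an interval are $O(1/(1+|k|))$, in both families. Taking products when $d=2$, we can write on $V$
\[
\ind_{B_b}-\frac{|B_b|}{N}=\sum_{0<|k|\le Q}c_{b,k}\varphi_k+r_b,\qquad |c_{b,k}|\le2,\qquad\sum_{x\in V}r_b(x)^2\le\frac{CN}{Q},
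\]
with $r_b$ real. The removal of the origin only adds a constant $O(1/N)$ to $r_b$. Summing the identity over $V$ gives $|\sum_xr_b(x)|\le CQ^d$. Summing it over $\sigma(B_a)$ gives
\begin{equation}\label{eq:expand}
M_{ab}-\bar M_{ab}=\sum_{0<|k|\le Q}c_{b,k}X_{k,B_a}(\sigma)+R_{ab},\qquad R_{ab}=\sum_{x\in\sigma(B_a)}r_b(x).
\end{equation}

Under the uniform law on the parity class, $\sigma(B_a)$ is a uniform subset of size $|B_a|$. Its indicator variables are negatively associated \cite{JP83}. Hoeffding's bound therefore applies to the positive and negative parts of $r_b$ separately. It follows that, under this law, $R_{ab}$ has mean $O(Q^d)$ and is sub-Gaussian with variance proxy $CN/Q$. The entropy inequality, applied to the square of the centred variable, gives under the law of $\sigma$
\[
\E[R_{ab}^2]\le\frac{CN}{Q}\big(H(\sigma)+1\big)+CQ^{2d}.
\]
The terms $R_{ab}$ thus contribute at most $CK^4Q^{-1}H(\sigma)+K^C$ to \eqref{eq:skeleton}. For large $n$ we have $CK^4Q^{-1}\le1/2$, so the term in $H(\sigma)$ can be absorbed on the left. Lemma~\ref{lem:blocks}, \eqref{eq:skeleton}, \eqref{eq:expand} and the Cauchy--Schwarz inequality give \eqref{eq:S1}.\qed

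\subsection{The colouring: proof of \eqref{eq:S2}}
Let $\Gamma=\Alt(V)\cap\prod_a\Sym(B_a)$, and let $\Pi$ average over $\Gamma$ on the right. Then
\begin{equation}\label{eq:three}
\Ent(f)=\big[\Ent(f)-\Ent(\Pi^Rf)\big]+\big[\Ent(\Pi^Rf)-\Ent(\Pi f)\big]+\Ent(\Pi f).
\end{equation}
The first term is bounded in Lemma~\ref{lem:blocks}.

The second term concerns only the parities of the blocks. Put $v=\sqrt{\Pi^Rf}$. The group $\Gamma/\Gamma_0$ has $2^{K-1}$ elements. On a set of this size one has $\Ent(v^2)\le CK\Var(v)$, by the log-Sobolev inequality for the complete graph \cite[Appendix]{DSC96}. So the second term is at most
\[
CK\max_{\gamma\in\Gamma}\|v-v(\cdot\,\gamma)\|^2 .
\]
Modulo $\Gamma_0$, each $\gamma\in\Gamma$ is a product of at most $K$ elements $\tau\tau'$, where $\tau$ and $\tau'$ are transpositions inside two different blocks. Such an element normalizes $\Gamma_0$, so that $\|v-v(\cdot\,\tau\tau')\|^2\le\delta^R(\tau\tau')$ by convexity. The left side depends only on the two blocks. We may therefore average the right side over all choices of $\tau$ and $\tau'$ in these blocks, which form a proportion at least $cK^{-4}$ of all pairs of transpositions. By \eqref{eq:word} and \eqref{eq:double}, the second term of \eqref{eq:three} is at most $CK^7N^{-1}\Dmf(\sigma)\le\Dmf(\sigma)$.

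For the third term, give colour $a$ to the sites of $\sigma(B_a)$. Then $w=\sqrt{\Pi f}$ is a function of the colouring, and the colouring is uniform under the reference measure. Let $Pw=\Av_\tau w(\tau\,\cdot)$. Theorem~\ref{th:lsi} gives
\[
\Ent(\Pi f)\le CN\log K\,\langle w,(1-P)w\rangle .
\]
By Young's rule and Frobenius' formula \cite{Dia88}, every eigenvalue of $P$ has the form $\binom N2^{-1}\sum_{(i,j)}(j-i)$. The sum runs over the boxes of a Young diagram of size $N$ with at most $K$ rows, and $i$ is the row index. The eigenvalues are thus at least $-NK/\binom N2\ge-1/2$, and so $1-P\le2(1-P^2)$. Since $\Pi$ commutes with left multiplication, convexity and \eqref{eq:double} give
\[
2\langle w,(1-P^2)w\rangle=\Av_{\tau,\tau'}\|w-w(\tau\tau'\,\cdot)\|^2\le\Av_{\tau,\tau'}\delta^L(\tau\tau')\le\frac4N\Dmf(\sigma).
\]
This proves \eqref{eq:S2}.\qed

\subsection{Proof of Proposition \ref{prop:upper}}
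Given $Z_t$, the permutation $\sigma_t$ has a deterministic sign and determines $Y_t$. By the chain rule, $H(t)$ is the sum of $H(Z_t)$ and the mean conditional entropy of $\sigma_t$. Multiplication by an element of $\Alt(V)$ preserves $Z_t$, so $\Dloc(Y_t)$ and $\Dmf(Y_t)$ are the means of their conditional versions. We may therefore apply Proposition~\ref{prop:static} given $Z_t$ and average.

Put $\beta=\lambda T\le1/4$ and $H_j=H(jT)$. By Assumption~\ref{as:local} and the choice of $J$, for large $n$,
\begin{equation}\label{eq:dissip}
\frac{Cn^2\log n}{J^2}\Dloc(Y_{(j+1)T})\le\frac{H_j-H_{j+1}}{4\beta}+\frac1n .
\end{equation}

\emph{First stage.} We always have $H(Z_t)\le\log(2n^2)$. For $0<|k|\le Q$, Assumption~\ref{as:modes} gives
\[
\E|X_{k,A}(\sigma_t)|^2\le2N^2e^{-2\lambda t}+N(\log n)^C .
\]
Let $F_j=Ne^{-2\beta j}+1$. Combining \eqref{eq:S1} and \eqref{eq:dissip}, we find $L=(\log n)^C$ such that $H_0=\log|\G|\le LN$ and
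\[
(1+4\beta)H_{j+1}\le H_j+4\beta LF_{j+1}\qquad(j\geq0).
\]
We have $F_j\le e^{2\beta}F_{j+1}\le(1+3\beta)F_{j+1}$. By induction, $H_j\le4LF_j$ for all $j$. In particular,
\[
H_{j_0}\le8L,\qquad\text{where } j_0=\Big\lceil\frac{\log N}{2\beta}\Big\rceil .
\]

\emph{Second stage.} For $j\ge j_0$ we have $H(Z_{(j+1)T})\le1/n$. Since $\log K\le C\log\log n$, the bounds \eqref{eq:S2} and \eqref{eq:dissip} and Assumption~\ref{as:global} give
\[
H_{j+1}\le\frac{C\log\log n}{\beta}(H_j-H_{j+1})+\frac2n .
\]
Equivalently,
\[
H_{j+1}-\frac2n\le\Big(1+\frac{\beta}{C\log\log n}\Big)^{-1}\Big(H_j-\frac2n\Big).
\]
As $\log(8L)\le C\log\log n$, we get $H_j\le1/\log n$ once $j\ge j_0+C(\log\log n)^2/\beta$. The entropy is non-increasing in time, so the proposition follows.\qed

\appendix

\section{The overhand shuffle}\label{app:over}
We take $T=1$ and the cosine modes, and write $q=1-p$.

\subsection{The slow modes}
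The interval $[a,b]$ is a packet with probability $q^{b-a}p^{\ind_{a>1}+\ind_{b<n}}$. For $x\le y$, the card at $x$ goes to $y$ exactly when its packet is $[x-j,y+j]$ for some $j\ge0$. If $x+y\le n$, then $j$ ranges from $0$ to $x-1$, and the transition probability is
\[
q^{y-x}\Big(p^2\sum_{j<x-1}q^{2j}+pq^{2(x-1)}\Big)=\frac{p}{1+q}\big(q^{y-x}+q^{x+y-1}\big).
\]
The case $x+y\ge n+2$ is symmetric, and the case $x+y=n+1$ differs by $O(q^n)$. The one-card kernel is symmetric, so for all $x,y$ it equals
\[
\frac{p}{1+q}\big(q^{|x-y|}+q^{x+y-1}+q^{2n+1-x-y}\big)+O(q^n).
\]
Up to $O(q^n)$, this is the kernel $\frac p{1+q}q^{|x-y|}$ on $\Z$ folded at $\frac12$ and $n+\frac12$. The mode $\varphi_k$ is invariant under both reflections. It is therefore an eigenfunction up to a uniform error $O(nq^n)$, with eigenvalue
\[
\Lambda_k=\frac{p^2}{1-2q\cos(\pi k/n)+q^2}.
\]
Put $\lambda_k=-\log\Lambda_k$. This is increasing in $k$ and of order $k^2/n^2$, and
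\[
\lambda:=\lambda_1=\frac{(1-p)\pi^2}{p^2n^2}\big(1+O(n^{-2})\big).
\]

Take $\Phi_t=X_{k,A}(\sigma_t)$. Changing the status of one gap affects only the cards in the packet obtained by leaving that gap uncut. If this packet has length $\ell$, then $\Phi_{t+1}$ changes by at most $\pi k\ell^2/n$. Since $\E\ell^4\le C$, the Efron--Stein inequality gives $\Var(\Phi_{t+1}\mid\mathcal F_t)\le Ck^2/n$. Lemma~\ref{lem:wilson} applies with $R=C\sqrt n$, and Assumption~\ref{as:modes} follows.

\subsection{Local moves}
Let $\epsilon_x$ be the indicator of a cut between $x$ and $x+1$, with $\epsilon_0=\epsilon_n=1$. Put $\xi_x=(\epsilon_{x-1},\epsilon_x,\epsilon_{x+1})$. Changing $\xi_x$ from $(1,1,1)$ to $(1,0,1)$ multiplies the step by $\tau_x=(x\ \,x+1)$, and $\tau_x$ commutes with the step in this case. The $\xi_x$ are independent when $x$ ranges over a residue class modulo $3$.

Apply Lemma~\ref{lem:info} with $\eta=0$, to each class and on each side. A local $3$-cycle is a product of two neighbouring $\tau_x$, so \eqref{eq:word} gives
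\begin{equation}\label{eq:lossless}
\Dloc(Y_{t+T})\le C\big(H(t)-H(t+T)\big).
\end{equation}
Since $\lambda Tn^2$ is bounded, this gives Assumption~\ref{as:local}. With Lemma~\ref{lem:paths} it also gives the second part of Assumption~\ref{as:global}.

The same change of $\xi_1$ reverses the sign of a step. The expected sign of a step is thus at most $1-c$ in absolute value, and $H(Z_t)\le(1-c)^{2t}$. Theorem~\ref{th:criterion} now yields the second line of Theorem~\ref{th:main}.

\section{The Rudvalis shuffle}\label{app:rud}
We take $T=n$ and the exponential modes, and write $q=1-p$. A step is $\tau^\epsilon r$, where $r(x)=x-1$ modulo $n$, $\tau=(n-1\ \,n)$, and $\epsilon$ is a Bernoulli$(p)$ variable.

\subsection{The slow modes}
The one-card eigenfunctions were found by Wilson \cite{Wil03}; we recall the computation. Set
\[
v(x)=\Lambda^{-x}\quad(x<n),\qquad v(n)=\frac{q\,v(n-1)}{\Lambda-p}.
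\]
The eigenvalue equation with eigenvalue $\Lambda$ holds at $x=2,\dots,n$. At $x=1$ it reads $\Lambda^{n-1}=p+q^2/(\Lambda-p)$. With $\Lambda=e^z$, it is enough to solve
\[
nz=-2\pi\ii k+F(z),\qquad F(z)=z+\log\Big(p+\frac{q^2}{e^z-p}\Big)=\frac pqz^2+O(|z|^3).
\]
For $0<|k|\le n^{1/4}$ and large $n$, the map $z\mapsto(-2\pi\ii k+F(z))/n$ is a contraction of the disc $|z|\le8|k|/n$. Its fixed point is
\[
z_k=-\frac{2\pi\ii k}{n}-\frac{4\pi^2p\,k^2}{q\,n^3}+O\Big(\frac{|k|^3}{n^4}\Big).
\]
Put $\lambda_k=-\operatorname{Re}z_k$. Since $z_{-k}=\bar z_k$, the smallest of these numbers is
\[
\lambda:=\lambda_1=\lambda_{-1}=\frac{4\pi^2p}{(1-p)n^3}\big(1+O(n^{-1})\big).
\]

We have $v(x)=\varphi_k(x)+O(k^2/n^2)$ for $x<n$, and $|v(n)-v(n-1)|\le C|k|/n$. Hence $\sum_x|v(x)-\varphi_k(x)|\le C$. The process $\Phi_t=\sum_{x\in A}v(\sigma_t(x))$ satisfies $\E[\Phi_{t+1}\mid\mathcal F_t]=e^{z_k}\Phi_t$. The two possible values of $\Phi_{t+1}$ differ by at most $C|k|/n$. Lemma~\ref{lem:wilson} applies with $R=C\sqrt n$, and Assumption~\ref{as:modes} follows.

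\subsection{Local moves}
Let $\tau_j=(j-1\ \,j)$, with sites and indices taken modulo $n$. Since $r^n$ is the identity, the product of $n$ steps is
\[
g=\tau_n^{\epsilon_n}\cdots\tau_1^{\epsilon_1}.
\]
Put $\xi_j=(\epsilon_{j-1},\epsilon_j,\epsilon_{j+1})$. If $\epsilon_{j-1}=\epsilon_{j+1}=0$, then $\tau_j$ commutes with all the factors. Changing $\xi_j$ from $(0,0,0)$ to $(0,1,0)$ therefore turns $g$ into $\tau_jg=g\tau_j$.

The indices split into at most five classes, within each of which the $\xi_j$ are independent. As in Appendix~\ref{app:over}, Lemma~\ref{lem:info} gives \eqref{eq:lossless}, and $\lambda Tn^2$ is bounded. Moreover $H(Z_t)\le|1-2p|^{2t}$. All the assumptions hold, and the third line of Theorem~\ref{th:main} follows.

\section{The fifteen puzzle}\label{app:puzzle}
We take $T=n^2\lceil\log n\rceil^3$ and the exponential modes. Here $N=n^2-1$. In this appendix, $\|\cdot\|_1$ denotes a sum over $V$.

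\subsection{Homogenization of the one-tile eigenfunction}
Fix $k$ with $0<|k|\le n^{1/4}$, and put $\theta=2\pi k/n$. A tile at relative position $y$ has absolute position $h+y$. We look for an approximate eigenfunction of the form
\[
\phi(h,y)=e^{\ii\theta\cdot(h+y)}\psi(y).
\]
A move in direction $e$ changes $h+y$ only if $y=e$, and then it changes it by $-y$. The expected increment of $\phi$ in one step is therefore $p\,e^{\ii\theta\cdot(h+y)}\mathsf L_\theta\psi(y)$, where
\begin{align*}
\mathsf L_0\psi(y)&=\frac14\sum_{e\in U}\big(\psi(s_ey)-\psi(y)\big),\\
\mathsf L_\theta\psi(y)&=\mathsf L_0\psi(y)+\frac14\ind_U(y)\big(e^{-\ii\theta\cdot y}-1\big)\psi(-y).
\end{align*}

\emph{The first corrector.} Let $\Delta w(y)=\frac14\sum_{e\in U}(w(y+e)-w(y))$ on the whole torus. Let $G$ be the mean zero solution of $-\Delta G=\ind_{\{0\}}-n^{-2}$, and set
\[
\alpha=\frac{G(0)-G(2\mathbf e_1)}4
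=\frac1{4n^2}\sum_{\vartheta\ne0}\frac{1-\cos2\vartheta_1}{1-\frac12(\cos\vartheta_1+\cos\vartheta_2)},
\]
where $\vartheta$ ranges over $\frac{2\pi}n\Z^2\cap(-\pi,\pi]^2$. The summand is bounded, and its gradient is $O(1/|\vartheta|)$. So $4\alpha$ is within $O(1/n)$ of the corresponding integral. That integral is the potential kernel of $\Z^2$ at $2\mathbf e_1$, which equals $4-8/\pi$ \cite[\S15]{Spi76}. Thus
\begin{equation}\label{eq:kappa}
\kappa:=\frac{1-\alpha}{1+\alpha}=\frac1{\pi-1}+O(n^{-1}).
\end{equation}

Define $\chi=(\chi_1,\chi_2)$ by
\[
\chi_j(y)=\frac{G(y+\mathbf e_j)-G(y-\mathbf e_j)}{4(1+\alpha)} .
\]
Then $\Delta\chi(y)=\ind_U(y)\,y/(4(1+\alpha))$. By the symmetries of $G$, we have $\chi(0)=0$ and $\chi(y)=-\frac{\alpha}{1+\alpha}y$ for $y\in U$. Consequently, on $V$,
\[
\mathsf L_0\chi(y)=\Delta\chi(y)+\frac14\ind_U(y)\big(\chi(-y)-\chi(0)\big)=\frac14\ind_U(y)\,y .
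\]
It follows that
\begin{equation}\label{eq:first}
\begin{aligned}
\mathsf L_\theta(1+\ii\theta\cdot\chi)(y)
&=\frac14\ind_U(y)\Big[\ii\theta\cdot y+\big(e^{-\ii\theta\cdot y}-1\big)\Big(1+\frac{\ii\alpha}{1+\alpha}\theta\cdot y\Big)\Big]\\
&=\ind_U(y)\Big[-\frac\kappa8(\theta\cdot y)^2+O(|\theta|^3)\Big].
\end{aligned}
\end{equation}

We shall use the bounds
\begin{equation}\label{eq:chi}
\|\chi\|_\infty\le C,\qquad\sum_{y\in\Z_n^2}\sum_{e\in U}|\ch i(y+e)-\chi(y)|\le C\log n .
\end{equation}
The first holds because the Fourier transform of $\chi$ is $O(1/|\vartheta|)$. For the second, let $F=\chi(\cdot+e)-\chi$. Its Fourier transform is bounded, and its values at $\vartheta$ and at a neighbouring frequency differ by $O(1/(1+n|\vartheta|))$. Parseval's identity gives $\sum_y(1+|y|^2)|F(y)|^2\le C\log n$, where $|y|$ is the distance to $0$ on the torus. Since $\sum_y(1+|y|^2)^{-1}\le C\log n$, the Cauchy--Schwarz inequality gives the claim.

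\emph{The second corrector.} Put
\[
\bar\lambda_k=\frac{\kappa|\theta|^2}{4N},\qquad b(y)=\frac\kappa8\ind_U(y)(\theta\cdot y)^2-\bar\lambda_k .
\]
Then $\sum_{y\in V}b(y)=0$ and $\|b\|_1\le C|\theta|^2$. The generator $\mathsf L_0$ is symmetric and irreducible, so the equation $\mathsf L_0\zeta=b$ has a mean zero solution.

Effective resistances on the torus are $O(\log n)$ \cite[Chapter 9]{LP17}. The same is true for the graph of $\mathsf L_0$, because a flow through the origin can be rerouted through the eight surrounding sites at a bounded cost. The energy $\mathcal E=\sum_{y,e}(\zeta(s_ey)-\zeta(y))^2$ thus satisfies
\[
(\osc\zeta)^2\le C\mathcal E\log n,\qquad \mathcal E=-8\sum_yb(y)\zeta(y)\le C|\theta|^2\osc\zeta .
\]
Hence
\begin{equation}\label{eq:zeta}
\|\zeta\|_\infty\le C|\theta|^2\log n,\qquad\sum_{y,e}|\zeta(s_ey)-\zeta(y)|\le Cn\sqrt{\mathcal E}\le Cn|\theta|^2\log n .
\end{equation}

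Set $\psi=1+\ii\theta\cdot\chi+\zeta$. By \eqref{eq:first} and \eqref{eq:zeta}, we have $\mathsf L_\theta\psi=-\bar\lambda_k+O(|\theta|^3\log n)\ind_U$. Since $|\theta|^2\le Cn^2\bar\lambda_k$, the bounds \eqref{eq:chi} and \eqref{eq:zeta} give $\|\psi\|_\infty\le2$ and
\begin{equation}\label{eq:psi}
\begin{gathered}
\|\psi-1\|_1\le Cn|k|,\qquad
\|\mathsf L_\theta\psi+\bar\lambda_k\psi\|_1\le C\bar\lambda_k\,n|k|\log n,\\
\sum_{y,e}|\psi(s_ey)-\psi(y)|\le C|\theta||k|\log n .
\end{gathered}
\end{equation}

\emph{The lift.} Let $\Phi_t=\sum_{x\in A}\phi(h_t,\sigma_t(x))$, $\Lambda=1-p\bar\lambda_k$ and $R=Cn|k|\log n$. The tiles occupy distinct sites, so sums over tiles are bounded by the sums over $V$ in \eqref{eq:psi}. The first bound there gives $||\Phi_t|-|X_{k,A}(\sigma_t)||\le R$. The second gives the drift condition of Lemma~\ref{lem:wilson}. The third, together with the phase change of the one tile that moves, gives
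\[
|\Phi_{t+1}-\Phi_t|^2\le C|\theta|^2|k|^2\log^2n\le p\bar\lambda_kR^2 .
\]
So Assumption~\ref{as:modes} holds with $\lambda_k=-\log(1-p\bar\lambda_k)$. By \eqref{eq:kappa},
\[
\lambda=\frac{p\,\pi^2}{(\pi-1)n^4}\big(1+O(n^{-1})\big).
\]

\subsection{Local moves}
We use the classical solution of the puzzle on a fixed board \cite{JS79,Wil74}.

\begin{theorema}\label{th:puzzle}
On a $5\times5$ board with the hole at any site, every even permutation of the tiles is produced by some closed walk of the hole.
\end{theorema}

For $\gamma\in\cC$, let $D_\gamma$ be the $5\times5$ square of the torus centred at the middle site of $\gamma$. Run the hole for ever, starting from the origin, and let $S_\gamma$ be the first time it lies in $D_\gamma$. At that time it is at the origin or on the outer ring of $D_\gamma$. So it is outside the support of $\gamma$, and the three tiles in the support have not yet moved.

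For each possible entry site, choose two closed walks in $D_\gamma$: one that acts trivially on the tiles, and one that acts as $\gamma$. By adding back-and-forth moves, we may assume that all these walks have the same length $m$, an absolute constant. Set $\xi_\gamma=0$ if the $m$ steps after $S_\gamma$ follow the first walk, $\xi_\gamma=1$ if they follow the second, and $\xi_\gamma=*$ otherwise. Given the past up to $S_\gamma$, the values $0$ and $1$ each have probability $\rho=(p/4)^m$.

Split $\cC$ into a bounded number of families, so that the squares of each family are at mutual distance greater than $m$. Within a family, the $m$ steps that determine one symbol end before another square can be reached. Each symbol thus has the same conditional law given everything observed before it is read, including which square it belongs to. The symbols of a family are therefore independent.

Let $g$ be the product of the first $T$ steps. Exchanging the two closed walks is a measure preserving bijection from $\{\xi_\gamma=0\}$ to $\{\xi_\gamma=1\}$, and it leaves the rest of the trajectory of the hole unchanged. After the exchange, tile $x$ follows the path formerly followed by tile $\gamma(x)$. Hence $g$ becomes $g\gamma$, unless $S_\gamma+m>T$.

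This last event is independent of $\xi_\gamma$. Expected hitting times on the torus are $O(n^2\log n)$ \cite[Chapter 10]{LP17}, so by the Markov property its probability is at most $\eta=e^{-c\log^2n}$. Lemma~\ref{lem:info}, applied to each family, now bounds $\sum_{\gamma\in\cC}\delta^R_{Y_{t+T}}(\gamma)$. The law of $Y_{t+T}$ is invariant under inversion, so $\delta^L=\delta^R$. We obtain
\[
\Dloc(Y_{t+T})\le C\big(H(t)-H(t+T)\big)+n^{-4}.
\]
Since $\lambda Tn^2\le C\log^3n$, Assumption~\ref{as:local} holds.

\subsection{Global moves}
We first show that every $3$-cycle of $V$ is a product of $O(n)$ generators of $\G$. In particular, $\G$ contains $\Alt(V)$.

Mark the three tiles, and take a $5\times5$ square $D$ containing the hole. By Theorem~\ref{th:puzzle}, a bounded number of moves inside $D$ brings the hole, and those marked tiles that lie in $D$, into the central $3\times3$ square. We may then translate $D$ by one unit without losing any of them. Marked tiles outside $D$ do not move. After $O(n)$ moves, $D$ has therefore collected all three marked tiles. Permute them cyclically by a closed walk in $D$, and then undo the earlier moves in reverse order. The result is the required $3$-cycle, with the hole back at its starting site.

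Now apply Lemma~\ref{lem:info} to a single step $g$, with $\xi_1=g$, taking for the two values the identity and $(s_e,e)$. This gives
\[
\delta^L_{Y_{s+1}}\big((s_e,e)\big)\le C\big(H(s)-H(s+1)\big)\qquad(e\in U).
\]
By \eqref{eq:word}, $\Dmf(Y_{s+1})\le Cn^4(H(s)-H(s+1))$. Since $\Dmf(Y_s)$ is non-increasing, averaging over $t\le s<t+T$ gives
\[
\Dmf(Y_{t+T})\le\frac{Cn^4}{T}\big(H(t)-H(t+T)\big).
\]

Finally, $\G/\Alt(V)$ is a subgroup of $\{\pm1\}\times\Z_n^2$, generated by two elements whose orders divide $2n$. The nontrivial eigenvalues of $(Z_t)$ have the form $1-p+\frac p2(\cos a_1+\cos a_2)$, with $a_1,a_2\in\frac\pi n\Z$ not both in $2\pi\Z$. Their moduli are at most $1-c/n^2$. Bounding relative entropy by the $\chi^2$ distance, we get $H(Z_t)\le2n^2e^{-ct/n^2}$.

This establishes Assumption~\ref{as:global}. As $\log N=2\log n+O(n^{-2})$, Theorem~\ref{th:criterion} yields the first line of Theorem~\ref{th:main}.\qed

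\end{document}
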